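# An Unstable Limit Group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two closed surface groups, joined along a filling pair of curves, are shown to form a hyperbolic limit group that is not stable in permutations, however many points may be added. This disproves a conjecture of Bradford, and gives a closed hyperbolic 3-manifold whose group is not flexibly stable.

## 1. Introduction

A theorem of Arzhantseva and Păunescu [3] says that two permutations which nearly commute are near two which do. A group is called *stable* when its defining relations behave in this way. Polycyclic groups [5] and finitely generated virtually free groups [15] are stable. Lazarovich, Levit and Minsky [16] proved that closed orientable surface groups are *flexibly* stable, which means that a small proportion of new points may be added. Free, free abelian and orientable surface groups are the basic examples of *limit groups*, the finitely generated fully residually free groups, and Bradford [7] conjectured that every limit group is stable.

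Fix a finite presentation of a group $\Gamma$, and let groups act on the right. A *$\delta$-almost action* of degree $n$ assigns a permutation of $[n]=\{1,\dots,n\}$ to each generator, so that each relator moves at most $\delta n$ points. Call it *$\varepsilon$-repairable* if there are a $\Gamma$-set $Y$, finite or not, and an injection $f:[n]\to Y$ such that $f(xg)=f(x)g$ for all but at most $\varepsilon n$ pairs of a point $x$ and a generator $g$. Call $\Gamma$ *repairable* if for each $\varepsilon>0$ there is a $\delta>0$ making all $\delta$-almost actions $\varepsilon$-repairable. Stability, flexible stability and the very flexible stability of [4, 14] each ask for this together with a restriction on $|Y|$.

**Theorem.** *There are a hyperbolic limit group $L$ and an $\varepsilon>0$ such that, for every $\delta>0$ and all large $n$, some $\delta$-almost action of $L$ of degree $n$ is not $\varepsilon$-repairable. In particular, $L$ is not stable, flexibly stable or very flexibly stable.*

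**Corollary.** *There is a closed hyperbolic 3-manifold whose fundamental group has none of these three properties.*

The closest earlier examples have other causes. Becker and Lubotzky [4] use property (T), or a finitely generated normal subgroup with unstable quotient, the latter giving small cancellation groups that are not flexibly stable. Ioana [14] shows that products such as $F_2\times\mathbf Z$ are not very flexibly stable. The group $L$ is just a graph of two surface groups with cyclic edge groups. There is also a contrast with unitary matrices, where Fournier-Facio and Willett [12] have proved that limit groups and 3-manifold groups are very flexibly stable in the normalised Hilbert–Schmidt norm.

The construction loosely resembles Higman's method of joining coset diagrams along handles, developed by Conder [10] and used by Everitt [11] to find the alternating quotients of Fuchsian groups. There the handles are short and every relation survives the joining. Here they are long, and a few relations are allowed to fail at their ends. Section 2 describes the group, Section 3 the diagrams, and Section 4 shows that the failures cannot be mended.

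## 2. The plan

Put $k=101$, and let $\pi$ be the $k$-cycle $(0,1,3,5,\dots,99,100,98,\dots,4,2)$ on $\mathbf Z/k$. Take squares indexed by $\mathbf Z/k$, and glue square $i+1$ to the right of square $i$ and square $\pi(i)$ above it. This gives a closed orientable surface $S$. Its vertices correspond to the cycles of $i\mapsto\pi(\pi^{-1}(i)+1)-1$, and this permutation is the single cycle
$$(0,4,\dots,96,\;99,95,\dots,3,\;100,\;97,93,\dots,1,\;2,6,\dots,98).\tag{1}$$
So $S$ has one vertex, its genus $g$ satisfies $2g-1=k$, and its group is
$$G=\langle\, h_i,v_i\ (i\in\mathbf Z/k)\mid h_iv_{i+1}=v_ih_{\pi(i)}\,\rangle,$$
where $h_i$ is the bottom and $v_i$ the left side of square $i$. The elements
$$a=h_0h_1\cdots h_{k-1},\qquad b=v_0v_{\pi(0)}\cdots v_{\pi^{k-1}(0)}$$
are freely homotopic to the horizontal and vertical curves $\alpha,\beta$ through the centres of the squares. These curves are simple, with algebraic intersection number $\pm k$. Hence both are non-separating, and $\{\langle a\rangle,\langle b\rangle\}$ is a malnormal family in $G$. With $G'$ a second copy of $G$, define
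$$L=\langle\, G,G',t\mid a=a',\ bt=tb'\,\rangle .$$

**Lemma 1.** *$L$ is a hyperbolic limit group.*

*Proof.* It is the group of a graph of groups with two vertices, carrying $G$ and $G'$, and two edges, carrying $\langle a\rangle$ and $\langle b\rangle$. Malnormality and the combination theorem [6] make it hyperbolic.

The class of limit groups contains $G$, and is closed under extending centralisers and taking finitely generated subgroups [9]. So it contains $E=\langle G,s_1,s_2\mid [s_1,a]=[s_2,b]=1\rangle$. Regard $E$ as a graph of groups with one vertex and two loops. The double cover unwrapping both loops has two vertices and four edges. Keeping one edge over each loop leaves the graph of groups of $L$, so $L$ embeds in $E$. ∎

To deduce the corollary we need three observations, of which the first two are familiar from [4, 14]. It is convenient to use sequences of maps $\theta_n:\Gamma\to\operatorname{Sym}(X_n)$ such that, for all $g,h$, the permutations $\theta_n(gh)$ and $\theta_n(g)\theta_n(h)$ agree on a proportion of points tending to 1. The group is repairable exactly when every such sequence admits injections into $\Gamma$-sets that are equivariant in the same limiting sense.

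1. A retract of a repairable group is repairable. Compose a sequence with the retraction, repair it, and restrict.

2. A subgroup $\Gamma_0$ of finite index in a repairable group $\Gamma$ is repairable. Induce a sequence to $X_n\times(\Gamma_0\backslash\Gamma)$, repair it, and restrict to the copy of $X_n$ over the trivial coset.

3. Conversely, $\Gamma$ is repairable if $\Gamma_0$ is. Given $\theta_n$, let $f_n:X_n\to Y_n$ repair its restriction to $\Gamma_0$. The group $\Gamma$ acts on the $\Gamma_0$-equivariant maps $F:\Gamma\to Y_n$ by $(Fg)(\gamma)=F(g\gamma)$. Fix a left transversal $\{\gamma_i\}$, and send $x$ to the map with $F(\gamma_i)=f_n(x\theta_n(\gamma_i))$. This is injective, and equivariant in the limit.

*Proof of the corollary.* Double $S\times[0,1]$ along annular neighbourhoods of $\alpha\times\{0\}$ and $\beta\times\{1\}$. The result is a compact, orientable, irreducible 3-manifold with boundary, whose group $L$ contains no $\mathbf Z^2$. By Thurston's hyperbolisation theorem [20], $L$ is a convex cocompact Kleinian group. Brooks [8] proved that every such group has a quasiconformal deformation contained in a cocompact Kleinian group. By Agol [1], the latter has a torsion-free, orientation-preserving, compact special subgroup $\Gamma$ of finite index. A quasiconvex subgroup of a compact special hyperbolic group is a retract of a subgroup of finite index [13], and this applies to $L\cap\Gamma$. If $\Gamma$ were repairable, observations 2, 1 and 3 would make $L$ repairable. ∎

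For the theorem we join two random coverings of $S$. A repair would have to cut them along closed curves or graphs, and these must often cross the lifts of $\alpha$ or of $\beta$. The joining forces the crossings to come in nearby pairs, which in a random covering is too unlikely. The local correction in Section 4 is modelled on the decoding of expander codes [19].

We shall use the formulas of Frobenius and Mednykh (see [17]). The number of pairs in $S_n$ with commutator $\sigma$ is $n!\sum_\chi\chi(\sigma)/\chi(1)$, summed over the irreducible characters. This is at most $n!\,p(n)$, where $p(n)=e^{O(\sqrt n)}$ is the partition function. Also,
$$|\operatorname{Hom}(G,S_n)|=(n!)^{2g-1}\sum_\chi\chi(1)^{2-2g}\ \ge\ (n!)^k.\tag{2}$$

From now on $C$ is an absolute constant, not always the same one. Terms $o(n)$ may depend on the fixed parameters $\varepsilon$ and $\lambda$ below, and are uniform in everything else.

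## 3. Coset diagrams

A *diagram* of degree $n$ is an $n$-sheeted covering $X$ of $S$, not necessarily connected, whose squares over square $i$ are labelled bijectively by $\Omega_i=\{i\}\times[n]$. Let $\Omega=\bigcup\Omega_i$, and write $yr$ and $yu$ for the squares to the right of and above $y\in\Omega$. The permutations $r,u$ determine $X$.

Name each vertex by the square of $\Omega_0$ having it as lower left corner. The 1-skeleton then describes an action of $G$ on $[n]$, in which $a$ and $b$ act as $r^k$ and $u^k$. Counting the labellings of the other squares and using (2), there are at least $(n!)^{2k-1}$ diagrams.

Name each horizontal edge by the square of which it is the bottom. Put
$$q=u^{-1}ru,\qquad z=qr^{-1}.$$
The edge $y$ is followed by $yr$ along the bottom of one row of squares, and by $yq$ along the top of the row beneath. Each cycle of $z$ consists of the $k$ horizontal edges ending at one vertex. Thus the *horizontal graph* $H$, formed by the vertices and horizontal edges, is determined by $r$ and $z$: its vertices are the cycles of $z$, and the edge $y$ runs from the cycle of $yr^{-1}$ to that of $y$.

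Now $z^k=1$, and $z$ permutes the $\Omega_i$ according to (1). So $z$ consists of bijections $z_1,\dots,z_k$ between consecutive sets in that order, with
$$z_k=(z_1\cdots z_{k-1})^{-1}.\tag{3}$$
By a *random $z$* we mean one with $z_1,\dots,z_{k-1}$ independent and uniform, whether or not it comes from a diagram. There are $(n!)^{k-1}$ possibilities for $z$ and $(n!)^k$ for $r$. Since $ru=uq$, a diagram is determined by $r$, $z$ and the value of $u$ at one square in each cycle of $r$.

Everything said about the horizontal direction has a vertical counterpart, obtained by exchanging $r$ with $u$ and bottom with left.

Let $R=\lfloor\log\log n\rfloor$. A trail is a walk repeating no edge, and a closed trail of length between 1 and $2R$ is *short*. Call a diagram *typical* if

- $r$ and $u$ each have at most $n^{2/3}$ cycles, and
- in each of the horizontal and vertical graphs, at most $n^{0.9}$ vertices lie on short closed trails.

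**Lemma 2.** *A uniformly random diagram is typical with probability tending to 1.*

*Proof.* As $\alpha$ is simple and non-separating, $a$ is conjugate to the first member of a standard generating system of $G$. Choose the images of all but the last pair of these generators, and count the last pair by Frobenius' formula. By (2), the probability that $a$ lies in a given union of conjugacy classes is at most $p(n)$ times that for a uniform permutation. For the latter, the mean of $2^{\text{number of cycles}}$ is $n+1$. So $r$ has more than $n^{2/3}$ cycles with probability at most $p(n)(n+1)2^{-n^{2/3}}\to0$.

Outside this event, each pair $(r,z)$ has at most $n^{n^{2/3}}$ times its probability under independent uniform choices. Under those choices, $H$ is the graph of $k$ independent uniform permutations. Let $j=\lceil n^{3/4}\rceil$. The expected number of families of $j$ disjoint short cycles is then at most
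$$(4k)^{(2R+1)j}/j!\le e^{-n^{3/4}}$$
for large $n$. So with probability tending to 1 our diagram has no such family, and some set of at most $2Rj$ vertices meets every short cycle of $H$. Fewer than $n^{0.9}$ vertices lie within distance $2R$ of that set. The vertical direction is the same. ∎

Fix an integer $\lambda\ge2$. A *handle* is a string of distinct vertices $x,xa,\dots,xa^{\lambda-1}$. The $k\lambda$ edges of the path labelled $a^\lambda$ from $x$ *belong* to the handle.

In a typical diagram $X$, work along the cycles of $a$ to mark out disjoint handles $A_1,\dots,A_N$, where $N=\lfloor n/\lambda-n^{2/3}\rfloor$. Do this by a fixed rule depending only on the permutation $a$, and so that $A_{j+1}=A_ja^\lambda$ with $o(n)$ exceptions. Mark out $A'_1,\dots,A'_N$ likewise in a typical diagram $X'$ for $G'$, of the same degree.

Let $\sigma$ be a bijection from the vertices of $X$ to those of $X'$ that joins the handles in reverse order,
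$$A_j\sigma=A'_{N+1-j},$$
while preserving the order within each handle. Define $\tau$ in the same way, using $b$ in place of $a$. The *composition* $[\![X,X']\!]$ lets $G$ act on the vertices of $X$ as before, lets $g'\in G'$ act as $\sigma g'\sigma^{-1}$, and lets $t$ act as $\tau\sigma^{-1}$.

**Proposition 1.** *For large $n$, the composition is a $(2/\lambda)$-almost action of $L$.*

*Proof.* The relations of $G$ and $G'$ hold exactly. We have $xa\sigma=x\sigma a'$ unless $x$ is the last vertex of a handle or lies in none, and there are at most $n/\lambda+o(n)$ such vertices. The same goes for $xb\tau=x\tau b'$. ∎

The rest of this section proves that, even when $r$ is known, the values of $u$ are nearly independent. Magee and Puder [18] obtained much finer estimates for fixed pieces of a random covering. We need an upper bound for pieces of size proportional to $n$.

**Lemma 3.** *Fix $r_0$, a set $\Delta$ of $d$ horizontal edges, and a map $\varphi:\Delta\to\Omega$. Consider the event that a random diagram is typical, that $r=r_0$, that $u^{-1}$ extends $\varphi$, and that deleting $\Delta$ disconnects no component of $H$. Its probability is at most*
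$$(n!)^{-k}\,(C/n)^d\,e^{o(n)}.$$

*Proof.* We may suppose that the event is non-empty. Specify $u$ at one square of each cycle of $r_0$ that misses $\Delta\varphi$, and enlarge $\Delta$ and $\varphi$ accordingly. There are $e^{o(n)}$ ways to do so. As $H$ has no more components than $r_0$ has cycles, $H-\Delta$ now has at most $2n^{2/3}$ components. Moreover, $z$ now determines the diagram. Let $Z$ be the set of $z$ that occur. It suffices to show that a random $z$ lies in $Z$ with probability at most $(C/n)^de^{o(n)}$.

*Segments.* Call the elements of $\Delta$ *marks*. For $z\in Z$ they divide the cycles of $q=zr_0$ into $d$ *segments*, each a sequence of steps $y\mapsto yq$ from one mark to the next. Since $u$ conjugates $r_0$ to $q$, the initial mark, final mark and length of each segment are determined by $r_0$ and $\varphi$. Name the segments by their initial marks, and fix an order on the names.

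An *arc* is a pair $(y,yz_i)$ with $i<k$. By (3), a step traverses either one arc forwards or $k-1$ arcs backwards, and then applies the known map $r_0$. The step from $y$ takes place at the terminal vertex of the edge $y$. Of the $k$ steps at a vertex, one shares an arc with each of the others, and every arc is traversed exactly twice.

Let $\Sigma(z)$ be the multigraph whose nodes are the segments, each arc joining the segments that traverse it. The degree $\ell_s$ of a segment $s$ is its number of traversals, and does not depend on $z\in Z$. The steps at any vertex lie in one component of $\Sigma(z)$, and the steps entering and leaving an unmarked edge lie in one segment. So $\Sigma(z)$ has at most $2n^{2/3}$ components.

*Forests.* We claim that for $z\in Z$ the number of maximal forests in $\Sigma(z)$ is at least
$$C^{-d}e^{-o(n)}\prod_s\ell_s.\tag{4}$$
The argument is in the spirit of Alon's count of spanning trees [2].

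Call $s$ *exceptional* if $\ell_s>R$ or if it passes through a vertex on a short closed trail of $H$, and *ordinary* otherwise. Since $\sum\ell_s\le2kn$, the sum of $\log\ell_s$ over the exceptional segments is at most $2kn(\log R)/R+kn^{0.9}\log R=o(n)$. An ordinary segment visits no vertex twice. Two ordinary segments share at most one vertex, as otherwise they would contain a short closed trail. So there are no loops or multiple arcs among the ordinary segments.

Put the ordinary segments in random order, followed by the exceptional ones. For ordinary $s$, let $j_s$ count its arcs to later segments. This stochastically dominates the uniform distribution on $\{0,\dots,\ell_s\}$, so the mean of $\log\max(1,j_s)$ is at least $\log(\ell_s!)/(\ell_s+1)\ge\log\ell_s-2$. Fix an order for which the sum of these logarithms is at least its mean. If every ordinary $s$ with $j_s>0$ picks an arc to a later segment, the result is a forest, and different choices give different forests. A maximal forest contains at most $2^d$ forests, and (4) follows.

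Root each tree of a maximal forest at its first-named segment. Given $z$, the forest is determined by the vector $(p_s)$, where the $p_s$-th traversal of $s$ is that of the arc to its parent, and $p_s=0$ for a root. There are at most $2^d\prod\ell_s$ vectors. By (4) and double counting, it remains to prove the following for each fixed vector.

$(*)$ *The probability that a random $z$ lies in $Z$, and that $(p_s)$ describes a rooted maximal forest of $\Sigma(z)$, is at most $(C/n)^de^{o(n)}$.*

*A schedule.* Take $z$ as in $(*)$. Discard the roots, and at most $d/\sqrt n\le k\sqrt n$ further segments, so that the forest falls into *pieces* of at most $\sqrt n$ segments. This is done by repeatedly discarding a lowest node whose remaining subtree has more than $\sqrt n$ nodes.

We list the pieces one at a time. Let $T$ be the number of segments in unlisted pieces, initially $T_0$. Let $U$ be the number of vertices through which no listed piece passes, initially $n$. A vertex lies on at most $k$ pieces, so some unlisted piece, with $j$ segments say, passes through at most $kUj/T$ of these $U$ vertices. If $T\ge2k\sqrt n$, list it next. This multiplies $U$ by at least $1-kj/T\ge(1-j/T)^{2k}$. Hence, throughout,
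$$U\ge n\,(T/T_0)^{2k}.$$
When $T<2k\sqrt n$, discard what is left. In all, $O(n^{2/3})$ segments have been discarded.

The *level* of a listed piece, and of its segments, is the least $i$ such that $T\ge2^{-i}T_0$ just after it is listed. No step reduces $T$ by more than half, so at most $2^{2-i}T_0$ segments have level $i$ or more. Therefore:

- the levels of the segments sum to at most $4d$;
- if level $i$ occurs, at least $2^{-2ki}n$ vertices lie on no piece of level at most $i$.

Schedule the segments level by level. Within a level, take the leaves of the pieces in order of name. However, as soon as all the children of a segment within its piece have been taken, take that segment next. Record the following *advice* for each segment $s$:

- its level, or 0 if it was discarded;
- whether it is a leaf of its piece;
- whether its parent $s'$ comes next, and if so, whether the arc from $s$ occurs on $s'$ before or after position $p_{s'}$.

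There are at most $C^d$ possibilities for the advice.

*Revealing $z$.* Fix the advice, and reveal a random $z$ arc by arc as follows. To treat a segment $s$ whose name is known, follow it forwards from its initial mark for $p_s-1$ traversals, and backwards from its final mark for $\ell_s-p_s$ traversals. This predicts both ends of the remaining arc, which belongs to a known $z_j$. *Test* whether $z_j$ contains the predicted arc.

If the advice says that the parent $s'$ comes next, follow the other traversal of this arc, in the direction away from position $p_{s'}$, until a mark is reached. That mark identifies $s'$. Otherwise go on to the next leaf.

Suppose $z$ is as in $(*)$ and has the given advice. Then this procedure follows the schedule, and all tests succeed. The arc tested for $s$ has not been revealed earlier, because its other traversal is on the parent of $s$, which has not been visited. If $s$ has level $i$, at least $2^{-2ki}n$ arcs of $z_j$ are still unrevealed.

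For a general $z$, abandon the procedure if the advice cannot be followed, if a predicted end is already used by a revealed arc of $z_j$, or if fewer than $2^{-2ki}n$ arcs of $z_j$ are unrevealed. A test of level $i$ then succeeds with conditional probability at most $2^{2ki}/n$. So all tests succeed with probability at most $2^{8kd}\,n^{-d+O(n^{2/3})}$. Summing over the advice gives $(*)$. ∎

## 4. The proof of the theorem

In view of Lemma 1 and Proposition 1, the theorem follows on taking $\lambda>2/\delta$ in the next statement.

**Proposition 2.** *There is an $\varepsilon>0$ with the following property. For every $\lambda\ge2$, with probability tending to 1, two independent random diagrams $X,X'$ are typical and $[\![X,X']\!]$ is not $\varepsilon$-repairable.*

Let $\varepsilon\le1/8$, to be chosen at the end. In steps (1)–(5), $X$ and $X'$ are typical, $n$ is large, and $f:[n]\to Y$ is an injection showing that their composition is $\varepsilon$-repairable. All counts are over the two diagrams together.

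**(1). Broken edges.**

Define $F$ on the vertices of $X\sqcup X'$ by $F(x)=F(x\sigma)=f(x)$. An edge from $x$ to $xg$ is *broken* if $F(xg)\ne F(x)g$. At most $\varepsilon n$ edges are broken.

Whenever changing $F$ at a single vertex reduces the number of broken edges, make the change and call that vertex *altered*. This stops after at most $\varepsilon n$ changes. From now on $F$ is the resulting map, which need not be injective.

A square is *damaged* if it has a broken side. It then has at least two, since its relation holds in $Y$. Let $M$ be the number of damaged squares. We claim that
$$n/(4\lambda)\le M\le2\varepsilon n.\tag{5}$$

The upper bound is clear. For all but $o(n)$ values of $j$, the handle $A_{j+1}$ directly follows $A_j$, and $A'_{N+2-j}$ directly follows $A'_{N+1-j}$. Suppose that these four handles contain fewer than $\lambda$ altered vertices, and that no broken edge belongs to them. Then for some $x\in A_j$ both $x$ and $x\sigma$ are unaltered, so $F(x)=F(x\sigma)$. Since $a=a'$ in $L$, it follows that $F$ agrees at all corresponding vertices of $A_{j+1}$ and $A'_{N+2-j}$. Some such pair is unaltered. But $A'_{N+2-j}=A_{j-1}\sigma$, and this contradicts the injectivity of $f$.

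An altered vertex or broken edge is involved for at most two values of $j$. So at least $\frac12(N-2\varepsilon n/\lambda)-o(n)$ horizontal edges are broken. Each is the bottom of a damaged square, and (5) follows.

**(2). Runs.**

A *run* is a maximal string $y,yr,yr^2,\dots$ of damaged squares. It is *closed* if it is a whole cycle of $r$, and there are $o(n)$ closed runs. The *weight* of a run is the number of broken tops plus the number of broken bottoms among its squares. A run that is not closed has weight at least 2: either it is one square with top and bottom broken, or its first and last squares each have a broken horizontal side.

A non-closed run of weight 2 is *crossing* if it has one broken top and one broken bottom, and *returning* otherwise. All other runs are *heavy*. Write

- $m$ for the number of broken horizontal edges,
- $I$ for the number of runs,
- $c$ for the number of crossing runs,
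- $w$ for the total weight of the heavy runs.

The weights sum to $2m$, and $j-2\ge j/3$ when $j\ge3$. So
$$m-I\ge w/6-o(n).\tag{6}$$

Around a vertex $x$ there are $4k$ half-edges, alternately horizontal and vertical. Two consecutive horizontal ones, with the vertical one between them, form a *wedge*. The horizontal edges of a wedge are the two tops, or the two bottoms, of squares $y,yr$. If both are broken, there are two possibilities. Either the run containing these squares is heavy, and we call the wedge *heavy*. Or it is the returning run $y,yr$, and we call the wedge a *U-turn*. In a U-turn, the broken sides of the two squares are exactly the three edges of the wedge. There are at most $w$ heavy wedges.

**Lemma 4.** *At a vertex carrying no loop, at least 14 wedges are not U-turns.*

*Proof.* Say that a half-edge from $x$ to $xg$, with $g$ a generator or its inverse, *proposes* the value $F(xg)g^{-1}$. It is unbroken exactly when it proposes $F(x)$. Since changing $F(x)$ brings no improvement, no value is proposed more often than $F(x)$. By the relations of the two squares, the three half-edges of a U-turn propose the same value.

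Let $\nu$ wedges fail to be U-turns. Then at most $2\nu$ half-edges are unbroken, and so $\nu>0$. Some string of at least $(2k-\nu)/\nu$ consecutive wedges consists of U-turns, so some value is proposed more than $2(2k-\nu)/\nu$ times. Hence $\nu^2+\nu>2k=202$, which gives $\nu\ge14$. ∎

Typical diagrams have only $o(n)$ vertices carrying loops.

**(3). Choosing a direction.**

Let $c^*,w^*$ be the vertical counterparts of $c,w$. Call a square *special* if it has a broken horizontal side and its horizontal run is not returning, or if the same holds vertically. There are at most $2c+w+2c^*+w^*$ special squares.

A damaged square $y$ that is not special has no two opposite sides broken. So it has exactly two broken sides, which meet at a corner $x$, and both its runs are returning. Cross one of these sides. If the next square is not special either, the two squares make up a returning run, and so its broken sides meet at the next corner round $x$.

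Continuing round $x$, we either reach a special square or find that every wedge at $x$ is a U-turn. In the second case $x$ carries a loop, by Lemma 4. Every damaged square therefore shares a vertex with a special square or a loop, whence
$$M\le32k\,(c+w+c^*+w^*)+o(n).$$
By (5), one of $c+w$ and $c^*+w^*$ is at least $M/(100k)$. We treat the case
$$c+w\ge M/(100k).\tag{7}$$
The other is symmetric, apart from one remark in step (5).

**(4). Reconnecting the horizontal graph.**

Delete the broken edges from the two horizontal graphs. A component that still contains a cycle either contains a short one or has more than $2R$ vertices, so there are $o(n)$ of these.

Any other component is a tree, and has a vertex with at most one unbroken horizontal half-edge. At that vertex all but at most two wedges are heavy or U-turns. By Lemma 4, it carries a loop or at least 12 heavy wedges. So there are at most $w/12+o(n)$ components.

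By restoring at most that many edges we can reconnect each original component. This leaves a set $\Delta$ of $d$ broken horizontal edges whose deletion disconnects nothing. By (6),
$$d\ge I+w/12-o(n).\tag{8}$$

**(5). Pairing the crossings.**

Call a vertex $x$ of $X$ *sound* if $x$ and $x\sigma$ are unaltered, so that $F(x\sigma)=F(x)$. In the vertical case, require instead that $x$ and $x\tau$ are unaltered and that $f(xt)=f(x)t$, so that $F(x\tau)=F(x)t$. Either way, at most $2\varepsilon n$ vertices are not sound.

Suppose $x$ and $xa^j$ are sound and lie in one handle. Consider the path $a^j$ from $x$ and the path $a'^j$ from $x\sigma$, which ends at $xa^j\sigma$. *Together they cannot contain exactly one broken edge.* Indeed, the relation $a=a'$ shows that $F(xa^j)=F(x)a^j$ if and only if $F(x\sigma a'^j)=F(x\sigma)a'^j$. Such an equation holds for a path with no broken edge, and fails for a path with exactly one. Vertically, the same follows from $bt=tb'$.

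For each pair of joined handles, number the edges belonging to each from 1 to $k\lambda$, so that the vertices have positions $0,k,\dots,k(\lambda-1)$. Call the positions $0$ and $k\lambda$ *anchors*. The sound vertices and anchors divide $(0,k\lambda]$ into half-open intervals. An interval with $j$ vertices in its interior has length $k(j+1)$. So the intervals containing a broken edge, in either diagram, have total length at most $k(2\varepsilon n+m)\le3k\varepsilon n$.

For each of these intervals, list in order of position its broken edges in both diagrams, along with any anchor at its ends. By the observation above, the list has at least two entries.

Each crossing run has one broken bottom, and all but $o(n)$ of these appear in the lists. In each list choose either the odd or the even places, whichever hold more bottoms of crossing runs, and call those runs *dependent*. Their number $J$ satisfies
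$$J\ge c/2-o(n).\tag{9}$$
Let each dependent run *refer* to an entry next to its own. This entry is an anchor or a broken bottom of a run that is not dependent. The distances from the dependent runs' entries to their references sum to at most $3k\varepsilon n$.

**(6). The count.**

The *pattern* of a repair consists of the damaged squares, the record of which have broken tops and which broken bottoms, the set $\Delta$, and the set of dependent runs. Fix the permutations $r,r'$ of the two diagrams. These determine the horizontal handles and $\sigma$. Fix also the numbers $M,I,c,w,d,J$, subject to (5), (7), (8) and (9).

Any pattern arising with these data can be recovered from the following.

- The first squares of the runs that are not dependent, taking any square of a closed run. There are at most $\binom{2kn}{I-J}$ choices.
- The lengths of these runs, and which of their tops and bottoms are broken. There are at most $C^M$ choices.
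- For each anchor and each broken bottom of these runs, whether it is referred to from the left, whether from the right, and from which diagram. There are $2N\le8M$ anchors, so at most $C^M$ choices.
- The distances in step (5), which locate the dependent runs. Since $J\le m\le\varepsilon n$, there are at most $(4k\varepsilon n)^J/J!$ choices.
- The shapes of the dependent runs, and the set $\Delta$. There are at most $C^M$ choices.

Since $M^j/j!\le e^M$ for every $j$, the number of patterns is at most
$$C^M\,(n/M)^I\,\varepsilon^J.\tag{10}$$

If a given pattern occurs, then in each diagram $u^{-1}$ sends the edges of $\Delta$ to damaged squares. There are at most $M^d$ possibilities for this map. Apply Lemma 3 to $X$ and to $X'$, which are independent, and note that $d\le M$. The probability that both are typical, have the given $r,r'$, and admit a repair with the given pattern is at most
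$$(n!)^{-2k}\,C^M\,(M/n)^d\,e^{o(n)}.\tag{11}$$

Multiply (10) by (11), and sum over the $(n!)^{2k}$ pairs $r,r'$. By (5), $M/n$ lies between $1/(4\lambda)$ and $2\varepsilon$. Using (8) and (9), and then (7), the result is at most
$$C^M(M/n)^{d-I}\varepsilon^Je^{o(n)}\ \le\ C^M(2\varepsilon)^{w/12+c/2}e^{o(n)}\ \le\ \bigl(C\,(2\varepsilon)^{1/(1200k)}\bigr)^Me^{o(n)}.$$

The constant $C$ depends on neither $\varepsilon$ nor $\lambda$. Choose $\varepsilon$ so that $C(2\varepsilon)^{1/(1200k)}\le\frac12$. For each $\lambda$, the bound is then at most $2^{-n/(4\lambda)}e^{o(n)}$. There are only polynomially many choices of the six numbers, and two of the direction. So the probability that $X,X'$ are typical with an $\varepsilon$-repairable composition tends to 0. Together with Lemma 2, this proves Proposition 2, and with it the theorem. ∎
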